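# Small-Time Steady-State Controllability of Semilinear Parabolic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper determines all polynomials $f$ with $f(0)=0$ for which the Partial Differential Equation (PDE) $u_t=u_{xx}+f(u)$, actuated at one end of an interval, can be transferred between any two steady states in arbitrarily short time. The transfer is possible if and only if $f$ is linear or has odd degree and positive leading coefficient. This answers a question of Coron for polynomial reaction terms, and in particular for $u_t=u_{xx}+u^3$. Under the same condition, every state can be driven in arbitrarily short time exactly onto any trajectory, and arbitrarily close to any continuous profile. The construction uses a dynamic extension with a large number of auxiliary variables and two simple Lyapunov functionals. The input first fills the interval with a large oscillation and then makes it collapse, leaving behind a prescribed profile.

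## 1. Introduction

The transfer of a system from one operating point to another is a basic task of control theory. For 1-D semilinear parabolic PDEs with boundary control, Coron and Trélat [7] proved that two steady states can be joined whenever they lie in the same connected component of the set of steady states. Their method is a quasi-static deformation, so it needs a long time. The same holds for its later developments [22,23]. Whether the time can be made arbitrarily small is a question of Coron [6, Open Problem 2]. Coron and Xiang [8] obtained a positive answer for the harmonic map heat flow by geometric means, and recorded that the question remains open even for the simplest 1-D nonlinear heat equation.

However, the available small-time results do not reach this problem. They are local [13,16], or require $f$ to grow more slowly than $|u|\log^{3/2}|u|$ [12], or use controls that act on the whole domain [10]. Results for growth below $|u|\log^2|u|$ are given in [17]. For faster growth there are obstructions, both for dissipative terms [2] and for even terms [12]. Notice also that steering the state to zero would not answer the question. The PDE is irreversible, and one must be able to leave the origin and build a prescribed large profile far from the actuator.

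In this paper we give a complete answer for polynomials with $f(0)=0$. In the favorable case, which contains $f(u)=u^3$, we show that the states reachable in any given time from any given state are dense.

Our construction has a formal resemblance to the design of Karafyllis [15]. There, a single boundary input is given one degree of freedom for each unstable mode by writing $u=w+\sum\varphi_iy_i$ with auxiliary variables $y_i$. The resulting system is analyzed by a functional that contains only single integrals and treats the unstable modes separately from the tail. These two features have counterparts in our open-loop steering. Our functions $\varphi_i$ live in a fictitious extension of the domain and *create* $N$ unstable modes, which the variables $y_i$ keep in balance. A single-integral Lyapunov functional shows that the oscillation invades the physical domain in a time independent of $N$. A mode-splitting functional, with the sign of the tail reversed, then allows us to assign the unstable modes.

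Several classical tools are also used. The overall plan is an instance of Coron's return method [5]. The $y_i$ are selected by Ważewski's principle [25], as in constructions of blow-up solutions [20], and by a maximum principle for a $P$-function [24]. The first functional belongs to Zelenyak's family [26], and we use it as Nash [21] used his logarithmic functional. The proof of our Liouville theorem draws on phase diffusion for wave trains [9] and on the energy flux estimates of [14]. The second functional is used as in the theory of dichotomies [4], together with the conjugation argument of [3].

The paper is organized as follows. Section 2 contains the main result. Section 3 describes the construction of the control. All proofs are collected in Section 4, and Section 5 contains concluding remarks.

**Notation.**

* $u[t]$ is the profile of $u$ at time $t$. $\|\cdot\|_q$ is the $L^q$ norm on the spatial interval under consideration.
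* $X=\{v\in C^0([0,1]):v(0)=0\}$, and $e^{t\Delta}$ is the Dirichlet heat semigroup on $(0,3)$.
* $c,C$ denote positive constants independent of the large parameter $N$, and $o(1)$ refers to $N\to\infty$.

## 2. Transfer Between Steady States in Small Time

Let $f$ be a real polynomial with $f(0)=0$ and consider the control system

$$u_t=u_{xx}+f(u),\quad x\in(0,1),\qquad u(t,0)=0,\quad u(t,1)=U(t).\tag{2.1}$$

Any other length reduces to this one by scaling. A *trajectory* on $[t_1,t_2]$ is a function $u\in C^0([t_1,t_2]\times[0,1])$ that vanishes at $x=0$ and satisfies the PDE in the sense of distributions. It is determined by $u[t_1]$ and by the continuous input $U$. Trajectories can be concatenated. A *steady state* is a trajectory that does not depend on $t$.

**Theorem 2.1:** *The following statements are equivalent.*

*(a) For every $T>0$ and all steady states $u_0,u_1$ there is a trajectory with $u[0]=u_0$ and $u[T]=u_1$.*

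*(b) For every $T>0$, every $u_0\in X$ and every trajectory $\hat u$ on $[0,T]$ there is a trajectory with $u[0]=u_0$ and $u[T]=\hat u[T]$.*

*(c) For every $T,\epsilon>0$ and all $u_0,u_1\in X$ there is a trajectory with $u[0]=u_0$ and $\|u[T]-u_1\|_\infty<\epsilon$.*

*(d) Either $\deg f\le1$, or $f$ has odd degree and positive leading coefficient.*

The new part is the sufficiency of (d) when $\deg f\ge3$. Its necessity follows from a classical barrier argument (compare [2] and [5, Chapter 7]).

**Example 2.2:** Let $f(u)=u^3$. Every slope $u_1'(0)\in\mathbb R$ gives a steady state. These states have arbitrarily large amplitudes and arbitrarily many zeros. Any two of them can be joined in any time. For $f(u)=-u^3$ or $f(u)=u^2$, some arbitrarily small steady states cannot be reached from zero before a positive time. ◁

We need the following quantitative form of the known local controllability to trajectories.

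**Lemma 2.3:** *There is $C_0>0$ with the following property. Let $\hat u$ be a trajectory on $[t_1,t_1+\tau]$, where $0<\tau\le1$, and let $\Lambda=\max\{|f'(s)|:|s|\le\sup|\hat u|+1\}$. If $v\in X$ and*

$$\|v-\hat u[t_1]\|_\infty\le\exp\big(-C_0(\tau^{-1}+\tau\Lambda+\Lambda^{2/3})\big),\tag{2.2}$$

*then there is a trajectory with $u[t_1]=v$ and $u[t_1+\tau]=\hat u[t_1+\tau]$.*

**Remark 2.4:** If both ends are actuated, (d) implies (a), (b), (c) with no restriction on the values at $x=0$. Indeed, (c) follows by applying Theorem 2.1 on $(-1,1)$, and the proof of Lemma 2.3 applies with $(0,2)$ replaced by $(-1,2)$.

## 3. Large Oscillations Are Faster than Quasi-Static Deformations

In this section $f$ has odd degree $p\ge3$ and positive leading coefficient. After scaling $u$, this coefficient is $1$. Fix a primitive $F\ge1$ of $f$ and put

$$q=p-1,\qquad K=N^{2/q},\qquad E(v)=\tfrac12(v')^2+F(v).$$

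We work with the extended system

$$u_t=u_{xx}+f(u),\quad x\in(0,3),\qquad u(t,0)=u(t,3)=0.\tag{3.1}$$

The restriction of a solution of (3.1) to $[0,1]$ is a trajectory of (2.1). The first lemma is a two-sided maximum principle for $E=E(u[t])(x)$.

**Lemma 3.1:** *Let $u$ be a non-stationary solution of (3.1) for $t>0$, or a bounded non-stationary solution of the same PDE on $\mathbb R^2$. Suppose that $E$ attains at $(t_0,x_0)$ its maximum or its minimum over $\{t_0-r<t\le t_0,\ |x-x_0|<r\}$, and that $(u_x,f(u))\ne(0,0)$ at this point. Then $u_x=0$ and $E_t\neq0$ at $(t_0,x_0)$.*

**The dynamic extension.** Let $v_0\in C^\infty([0,3])$ vanish at $0$ and on $[2,3]$, and have finitely many intervals of monotonicity. Fix $\varphi\in C_c^\infty((0,1))$, nondecreasing on $[0,\frac12]$, nonincreasing on $[\frac12,1]$, and equal to $1$ near $\frac12$. Consider the initial conditions

$$u[0]=v_0+\sum_{i=1}^N\varphi_iy_i,\qquad\varphi_i(x)=(-1)^i\varphi\big(N(x-2)-i+1\big).\tag{3.2}$$

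They all agree on $[0,1]$. We call $v$ *$(N,\beta)$-alternating* if $\{|v|>\beta\}$ is the union of $N$ nonempty sets ("groups"), ordered from left to right, with $(-1)^iv>0$ on the $i$-th group.

**Lemma 3.2:** *There are $M,m\ge1$ such that, for every sufficiently small $T_1>0$ and every $N$, some $y\in\mathbb R^N$ has the following property. The solution $\bar u$ of (3.1), (3.2) exists on $[0,T_1]$. Every profile $\bar u[t]$ has at most $N+m$ intervals of monotonicity and is $(N,\beta)$-alternating for some $\beta\in[1,M+1]$.*

**The Lyapunov functional.** Define

$$V(v)=\int_0^3\left(v'\sqrt{\frac2{F(v)}}\arctan\frac{v'}{\sqrt{2F(v)}}-\log E(v)\right)dx,\qquad d(v)^2=\int_0^3\frac{(v''+f(v))^2}{E(v)}dx.\tag{3.3}$$

**Lemma 3.3:** *Along solutions of (3.1) we have $\dot V=-d^2$. Moreover, there are numbers $c_N$ and a constant $C=C(f,m)$ with the following property. If $v\in C^2([0,3])$ vanishes at $0$ and $3$, has at most $N+m$ intervals of monotonicity, and is $(N,\beta)$-alternating for some $\beta\ge1$, then*

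$$\|\log E(v)-\log K^{p+1}\|_\infty+|V(v)-c_N|\le C(1+d(v)).\tag{3.4}$$

Inequality (3.4) will force $\bar u$ to have amplitude of order $K$ and wavelength of order $1/N$ on the *whole* interval. At this scale the PDE reduces to

$$v_s=v_{\xi\xi}+v^p.\tag{3.5}$$

Let $S$ solve $S''+S^p=0$ with $S(0)=0$, $S'(0)=\sqrt{2/(p+1)}$, and let $\varpi$ be its first positive zero. Every pair $(v,v_\xi)\ne(0,0)$ has polar coordinates $k>0$ and $\theta$ (modulo $2\varpi$), given by

$$v=kS(\theta),\quad v_\xi=knS'(\theta),\qquad n=k^{q/2},\quad k^{p+1}=\tfrac{p+1}2v_\xi^2+v^{p+1}.\tag{3.6}$$

**Lemma 3.4:** *Every solution of (3.5) on $\mathbb R^2$ with $0<\inf k\le\sup k<\infty$ is stationary. Hence it equals $kS(n\xi+\theta_0)$ with constants $k,\theta_0$.*

The next lemma provides a solution $W$ that describes the collapse of $S$, and a perturbation $\Psi$ that survives the collapse.

**Lemma 3.5:** *There is $\mu>0$ such that $\psi''+pS^q\psi=\lambda\psi$ has no bounded nonzero solution on $\mathbb R$ for $0<\lambda<\mu$. Moreover, there are smooth functions $W(\tau,\theta),\Psi(\tau,\theta)$ on $\mathbb R^2$, $2\varpi$-periodic in $\theta$, with $W=0$ for $\theta\in\varpi\mathbb Z$ and*

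$$W_\tau=W_{\theta\theta}+W^p,\qquad\Psi_\tau=\Psi_{\theta\theta}+pW^q\Psi.$$

*Together with their derivatives, $W-S$ and $\Psi$ are $O(e^{\mu\tau})$ as $\tau\to-\infty$, while $W$ and $\Psi-1$ are $O(e^{-c\tau})$ as $\tau\to+\infty$.*

Given a time $t_0$, we use the scaled variables

$$s=N^2(t-t_0),\qquad\xi=Nx,\qquad v=u/K.$$

Then (3.1) becomes

$$v_s=v_{\xi\xi}+f_N(v),\quad\xi\in(0,3N),\qquad v(s,0)=v(s,3N)=0,\tag{3.7}$$

where $f_N(v)=K^{-p}f(Kv)$. The polynomial $f_N(v)-v^p$ has no constant term and its coefficients are $O(K^{-1})$.

**Theorem 3.6:** *Fix $T_1$ as in Lemma 3.2. For large $N$ there is $t_0\in(T_1/3,2T_1/3)$ such that the scaled version $\bar v$ of $\bar u$ has the following properties for $-N^{3/2}\le s\le0$.*

*(i) Its amplitude $k$, defined by (3.6), satisfies $k_0\le k\le C$ with $k_0>0$ independent of $N$.*

*(ii) $\sup|\bar v_s|=o(1)$.*

*(iii) $\int_s^0\|\bar v_s[s']\|_2^2\,ds'\le C|s|/N$.*

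*(iv) The Dirichlet operator $L(s)=\partial_\xi^2+f_N'(\bar v[s])$ has no spectrum in $[\gamma,3\gamma]$, where $\gamma=\mu k_0^q/5$.*

**Assignment of the unstable modes.** The gap in (iv) allows us to correct approximate solutions that emanate from $\bar v$.

**Lemma 3.7:** *There are $\eta,\delta,C>0$ such that the following holds for large $N$ and $2\le s_*\le N^{3/2}$. Let $w\in C^{1,2}([-s_*,0]\times[0,3N])$ vanish at $\xi=0,3N$ and satisfy $|w|\le2\eta$. Put*

$$r=w_s-w_{\xi\xi}-f_N(\bar v+w)+f_N(\bar v),\qquad r^\sharp(\xi)^2=\int_{-s_*}^0\int_0^{3N}\frac{e^{-4\gamma s}\,r(s,\xi')^2}{\cosh^2(\delta(\xi-\xi'))}\,d\xi'ds.$$

*If $C\|r^\sharp\|_\infty\le\eta$, then (3.7) has a solution $v$ on $[1-s_*,0]$ with*

$$|v-\bar v-w|(s,\xi)\le Ce^{2\gamma s}r^\sharp(\xi).\tag{3.8}$$

These solutions come within $\exp(-cN^{3/2})$ of $\bar u$, whereas Lemma 2.3 bridges a distance $\exp(-CN^{4/3})$. They are therefore reachable. This leads to the following result.

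**Theorem 3.8:** *For all $u_0,u_1\in X$ and $T,\epsilon>0$ there are $T'\in(0,T]$ and a trajectory on $[0,T']$ with $u[0]=u_0$ and $\|u[T']-u_1\|_\infty<\epsilon$.*

## 4. Proofs of Main Results

Besides standard parabolic estimates and maximum principles, we use the following facts from [1,19].

**(Z)** Let $w\not\equiv0$ solve $w_t=w_{xx}+b(t,x)w$ with $b$ bounded, on a compact interval, with homogeneous Dirichlet conditions, homogeneous Neumann conditions, or non-vanishing boundary values. After the initial time, the number of zeros of $w[t]$ is finite and nonincreasing, and it drops at every multiple zero. The number of sign changes never exceeds that of the initial profile. For a bounded solution on the whole line, the zeros of $w[t]$ are isolated.

In particular, if a solution $u$ as in Lemma 3.1 had $u_t=0$ on an open set, it would be stationary. Fact (Z) also applies to $u_x$ for solutions of (3.1), since $u_{xx}=0$ at the endpoints.

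**Proof of Lemma 2.3:** Extend $\hat u$ by $\hat u(t,x)=\hat u(t,1)$ for $x\in[1,2]$. Extend $w_0=v-\hat u[t_1]$ linearly, so that $w_0(2)=0$. For bounded $a(t,x)$ consider

$$w_t=w_{xx}+aw+h1_{(1,2)},\qquad w(t,0)=w(t,2)=0,\qquad w[t_1]=w_0.$$

By [11], if $|a|\le\Lambda$ there is a control with $w[t_1+\tau]=0$ and

$$\|h\|_{L^2}\le\exp\big(C(\tau^{-1}+\tau\Lambda+\Lambda^{2/3})\big)\|w_0\|_2.$$

Since $\sup|w|\le e^{\tau\Lambda}(\|w_0\|_\infty+C\|h\|_{L^2})$, condition (2.2) with $C_0$ large gives $|w|\le1$.

To each continuous $z$ with $|z|\le1$, associate the set of all such $w$ for $a=\int_0^1f'(\hat u+\lambda z)d\lambda$. These sets are nonempty and convex. They lie in a fixed compact subset of $C^0$, because $w$ differs from the free heat flow of $w_0$ by a function bounded in $H^1_tL^2_x\cap L^2_tH^2_x$. The correspondence has closed graph. Kakutani's theorem, applied as in [12], gives a fixed point $w$. The restriction of $\hat u+w$ to $[0,1]$ is the required trajectory. ◁

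**Proof of Lemma 3.1:** Direct differentiation gives

$$E_x=u_xu_t,\qquad E_t-E_{xx}=bE_x,\qquad b=\frac{f(u)-u_{xx}}{u_x},\tag{4.1}$$

where the second identity holds wherever $u_x\ne0$. Suppose that the extremal value is attained at a point of the given set where $u_x\ne0$. The strong maximum principle makes $E$ constant on an open set where $u_x\neq0$; at an endpoint we also use Hopf's lemma and $E_x=0$. Then $u_t=0$ on that set, which is excluded.

Hence $Q=|E-E(t_0,x_0)|$ is positive wherever $u_x\ne0$ in the given set. At $(t_0,x_0)$ we have $u_x=0$ and $f(u)\ne0$. In particular $x_0$ is not an endpoint.

Suppose that $E_t=f(u)u_t$ vanishes at $(t_0,x_0)$. Then $u_t=0$, $u_{xx}=-f(u)\ne0$ and $E_{xx}=0$ there. Since $Q[t_0]$ is smooth and nonnegative,

$$Q(t_0,x_0+z)=O(z^4).\tag{4.2}$$

Near the point, the zeros of $u_x$ form a smooth curve $x=\chi(t)$. In the variable $z=x-\chi(t)>0$ we have $Q_t=Q_{zz}+\tilde bQ_z$, where $\tilde b=b+\chi'$ and $z\tilde b\to-2$ as $(t,z)\to(t_0,0)$. The function $B=z^{7/2}-(t_0-t)^2$ satisfies

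$$B_t-B_{zz}-\tilde bB_z=2(t_0-t)-\tfrac72z^{3/2}\big(\tfrac52+z\tilde b\big)<0$$

on $\{0<z\le r',\ 0\le t_0-t\le z^{7/4}\}$ if $r'$ is small. It vanishes on the curved side of this region, and $Q>0$ on the side $z=r'$. By comparison, $Q\ge cB$ in the region. At $t=t_0$ this contradicts (4.2). ◁

**Proof of Lemma 3.2:** Put

$$M=1+\|v_0\|_\infty,\quad C_1=1+\max_{|s|\le M+3}|f(s)|,\quad\beta(t)=M+C_1t,\quad\alpha(t)=\beta(t)+1,$$

and let $T_1\le1/C_1$. For a large number $E_*$, depending on $N$, define $K_i>M+3$ by $F((-1)^iK_i)=E_*$. Let $y$ range over $Y=\prod_i[\alpha(0),K_i]$.

For large $E_*$ we have $E_*-F((-1)^is)\ge cK_i^p(K_i-s)$ on $[0,K_i]$. Since $1-\varphi$ is smooth and nonnegative, we also have $(\varphi_i')^2\le CN^2(1-|\varphi_i|)$. Consequently, for $E_*$ large,

$$E(u[0])\le E_*,\quad\text{with equality only where }y_i|\varphi_i|=K_i\text{ for some }i.\tag{4.3}$$

None of the profiles (3.2) is stationary, since each vanishes on an interval.

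Call $(t,y)$ *admissible* if the solution exists on $[0,t]$ and, at every time $t'\in[0,t]$:

* $E\le E_*$;
* $u[t']$ is $(N,\beta(t'))$-alternating;
* the maximum $a_i(t',y)$ of $|u[t']|$ over the $i$-th group is at least $\alpha(t')$.

Then also $a_i\le K_i$. For each $y$, the admissible times in $[0,T_1]$ form a closed interval $[0,\tau(y)]$, and $a(0,y)=y$.

*Local description.* Fix an admissible pair $(t_1,y)$. Choose zeros $0=z_0<\dots<z_N=3$ of $u[t_1]$ that separate the groups, and put $J_i=[z_{i-1},z_i]$. The functions $\tilde a_i=\max_{J_i}(-1)^iu$ are continuous near $(t_1,y)$. For nearby pairs we have $\tilde a_i>\beta$, and $(-1)^iu>-\alpha$ on $J_i$.

If such a pair is admissible, the first inequality shows that the $i$-th group contains the maximizers in $J_i$ and meets no intervals other than $J_i,J_{i\pm1}$. The second shows that its maximum is attained in $J_i$. Thus $a_i=\tilde a_i$ at all nearby admissible pairs.

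Moreover, $\beta'>|f(\pm\beta)|$. Comparison on each $J_i$ gives $(-1)^iu\ge-\beta(t)$ for $t$ slightly larger than $t_1$. So $u[t]$ remains $(N,\beta(t))$-alternating for these $t$.

*Interior points do not exit.* Suppose $\alpha(t_1)<a_i<K_i$ for all $i$. If $E=E_*$ at some point at time $t_1$, then $u_x=0$ there, by Lemma 3.1 or by (4.3). This gives $a_i=K_i$ for some $i$, a contradiction. So $E<E_*$ at time $t_1$, and slightly later times are admissible.

*Boundary points exit at once.* If $a_i=\alpha(t_1)$, comparison on $J_i$ with $\alpha(t_1)+(C_1-1)(t-t_1)$ gives $\tilde a_i<\alpha(t)$ for $t$ slightly larger than $t_1$. If $a_i=K_i$, then $(-1)^iu_t>0$ at a maximizer. For $t_1>0$ this follows from Lemma 3.1, since there $f(u)u_t=E_t>0$. For $t_1=0$ it holds because $\varphi$ is constant near $\frac12$. Hence $\tilde a_i>K_i$ for $t$ slightly larger than $t_1$.

Now suppose that $\tau(y)<T_1$ for all $y$. Then $a(t,y)$ lies on the boundary of the box $\prod_i[\alpha(t),K_i]$ for $t=\tau(y)$, and in its interior for $t<\tau(y)$. Immediate exit and the local description make $\tau$ upper semicontinuous. It is also lower semicontinuous: if $y^j\to y$ and $\tau(y^j)\to t'<\tau(y)$, then the boundary points $a(\tau(y^j),y^j)$ would converge to the interior point $a(t',y)$.

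After an affine identification of the boxes, $y\mapsto a(\tau(y),y)$ is therefore a retraction of $Y$ onto $\partial Y$. This is impossible, so $\tau(y)=T_1$ for some $y$. The bound on the number of intervals of monotonicity follows from (Z) applied to $u_x$. ◁

**Proof of Lemma 3.3:** Regard $E$ as a function of $(u,z)=(v,v')$. The integrand of $V$ is $\ell=zG-\log E$, where $G=\int_0^zE(u,\zeta)^{-1}d\zeta$. We have $\ell_z=G$ and $\ell_u=zG_u-f/E$. Integration by parts gives

$$\dot V=\int(\ell_u-\partial_x\ell_z)u_t\,dx=-\int u_t^2/E\,dx=-d^2.$$

Let $R=v''+f(v)$ and $\kappa=q/(2p+2)$, so that $N=(K^{p+1})^\kappa$. Since $E'=v'R$ and $(v')^2\le2E$,

$$\int|(\log E)'|\le\sqrt2\int|R|E^{-1/2}\le Cd.\tag{4.4}$$

*Lower bound for $E$.* Choose critical points $x_1<\dots<x_N$ with $a_i=(-1)^iv(x_i)\ge1$. Let $J_i$ be the interval from $x_i$ to the next zero of $v$. If $E\le2E(x_i)$ on $J_i$, then $|v'|\le Ca_i^{(p+1)/2}$ there, so $|J_i|\ge ca_i^{-q/2}$. By (4.4), this condition fails for at most $Cd$ indices. Therefore

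$$\sum_ia_i^{-q/2}\le C(1+d).\tag{4.5}$$

As $a_i^{q/2}\le C(\max E)^\kappa$, we obtain $N\le C(1+d)(\max E)^\kappa$.

*Upper bound for $E$.* Let $E_0=\min E$, which we may assume to be large. Choose $a=cE_0^{1/(p+1)}$ so that $F\le E_0/2$ on $[-a,a]$. Take an interval of monotonicity of length at least $3/(N+m)$. On its part where $|v|\le a$ we have $|v'|\ge\sqrt{E_0}$, so this part has length at most $CE_0^{-\kappa}$.

The remainder consists of at most two intervals. On each of them $f(v)$ has a fixed sign, and $|f(v)|E^{-1/2}\ge cE_0^\kappa e^{-Cd}$ by (4.4). Integrating

$$\big(v'E^{-1/2}\big)'=-f(v)E^{-1/2}+RE^{-1/2}\Big(1-\frac{(v')^2}{2E}\Big)$$

bounds their lengths by $C(1+d)e^{Cd}E_0^{-\kappa}$. Hence $E_0^\kappa\le Ne^{C(1+d)}$. Together with the lower bound and (4.4), this proves the first estimate in (3.4).

*Estimate of $V$.* Let $\Gamma'=\pi/\sqrt{2F}$ and $\Gamma_*=\Gamma(+\infty)-\Gamma(-\infty)<\infty$. The inequality $0\le\frac\pi2-\arctan\zeta\le1/\zeta$ for $\zeta>0$ gives $|zG-|z|\Gamma'(u)|\le2$. Thus

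$$V(v)=\int|(\Gamma(v))'|-\int\log E+O(1).$$

The first integral is at most $(N+m)\Gamma_*$. It is at least $(N-1)\Gamma_*-C\sum a_i^{-q/2}$, because $|\Gamma(\pm\infty)-\Gamma(\pm a)|\le Ca^{-q/2}$ for $a\geq1$. By (4.5), the second estimate in (3.4) holds with $c_N=N\Gamma_*-3\log K^{p+1}$. ◁

**Proof of Lemma 3.4:** Put $j=(p+3)/2$. Differentiation of (3.6) gives

$$k^p\,dk=v_\xi\,dv_\xi+v^p\,dv,\qquad k^j\,d\theta=\tfrac{p+1}2v_\xi\,dv-v\,dv_\xi.$$

Hence, for any smooth profile with $k>0$ and $R=v_{\xi\xi}+v^p$,

$$k_\xi=k^{-p}v_\xi R,\qquad\theta_\xi=n-k^{-j}vR.\tag{4.6}$$

For our solution $R=v_s$, all derivatives of $v$ are bounded, and $\theta$ has a smooth real-valued lift. Let $A=k^{-j}vv_s$ and $D=2j/q$. The formula for $d\theta$ gives $\theta_s=Dn_\xi-A_\xi+B$, where $B=-jk^{-j-p-1}vv_\xi v_s^2$. Since $n=\theta_\xi+A$,

$$\theta_s=D\theta_{\xi\xi}+(D-1)A_\xi+B,\qquad|A|\le C|v_s|,\quad|B|\le Cv_s^2.\tag{4.7}$$

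Also,

$$v_s^2=\Big(\frac{k^{p+1}}{p+1}\Big)_{\xi\xi}-\Big(\frac{v_\xi^2}2-\frac{v^{p+1}}{p+1}\Big)_s.$$

Testing against a cutoff function shows that $\iint v_s^2\le Cr$ on every rectangle with time side $r^2$ and space side $r$.

Let $G(\tau,\xi)$ be the kernel of $\partial_\tau-D\partial_\xi^2$. For a base point $(s_0,\xi_0)$ put

$$\mathcal M(\tau)=\int\theta_\xi(s_0-\tau,\xi)\,G(\tau,\xi-\xi_0)\,d\xi.$$

By (4.7), $\mathcal M'=\int(BG_\xi-(D-1)AG_{\xi\xi})\,d\xi$. For $r^2\le\tau\le4r^2$ we have $r^2|G_\xi|+r^3|G_{\xi\xi}|\le Ce^{-|\xi-\xi_0|/r}$. Summing over rectangles and using the Cauchy–Schwarz inequality, we get

$$\int_{r^2}^{4r^2}|\mathcal M'|\,d\tau\le Cr^{-2}r+Cr^{-3}(r\cdot r^3)^{1/2}\le C/r.$$

Thus $|\mathcal M(\tau)-\mathcal M_\infty|\le C\tau^{-1/2}$ for some $\mathcal M_\infty$, with $C$ independent of the base point. The limit $\mathcal M_\infty$ is also independent of the base point. Indeed, $\theta_\xi$ is bounded, and the kernels of two base points, evaluated at the same time $s\to-\infty$, differ by $o(1)$ in $L^1$.

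Choose base points along which $n\to\sup n$. A subsequence of the translates of $v$ converges to a solution whose amplitude $k$ has a global maximum at the origin. By Lemma 3.1 for $f(v)=v^p$, this limit is stationary, so its phase satisfies $\theta_\xi\equiv\sup n$. Therefore $|\sup n-\mathcal M_\infty|\le C\tau^{-1/2}$ for all $\tau$, that is, $\sup n=\mathcal M_\infty$. In the same way $\inf n=\mathcal M_\infty$.

So $k$ is constant and $v_\xi v_s=0$. On an open set where $v_\xi=0$ we would have $v=\pm k$. Hence $v_s\equiv0$. ◁

**Proof of Lemma 3.5:** Let $\mu$ be the top Dirichlet eigenvalue of $\partial_\theta^2+pS^q$ on $(0,\varpi)$, with eigenfunction $0<\psi_1\le S$. Testing with $S$ gives $\mu>0$. The potential has period $\varpi$ and is symmetric about $\varpi/2$. Hence the odd periodic extension of $\psi_1$ is $\varpi$-antiperiodic, with one zero per period. The function $S'$ has the same properties, with eigenvalue $0$. By the oscillation theory of Hill's equation [18, Chapter 2], $(0,\mu)$ is the first instability interval. This proves the first assertion.

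On $(0,\varpi)$ the function $z=S-W$ must solve $z_\tau=z_{\theta\theta}+S^p-(S-z)^p$. For $0\le z\le S$ the reaction term lies between $pS^qz-Cz^2$ and $pS^qz$. So, for $C'$ large and $\tau$ very negative,

$$(e^{\mu\tau}-C'e^{2\mu\tau})\psi_1\quad\text{and}\quad e^{\mu\tau}\psi_1$$

are ordered sub- and supersolutions. They enclose a solution, which gives a non-stationary $W$ with $0\le W\le S$, defined for all $\tau$.

The energy of $W$ decreases, so its limit points as $\tau\to+\infty$ are equilibria $\tilde S\ne S$ with $0\le\tilde S\le S$. The identity $\int S\tilde S(S^q-\tilde S^q)=0$ forces $\tilde S=0$. The convergence is exponential because $0$ is linearly stable. Extend $W$ as an odd $2\varpi$-periodic function.

Let $\mu_0\ge\mu$ be the top periodic eigenvalue, with eigenfunction $\psi_0>0$. Since $\int_{-\infty}^0\|W^q-S^q\|_\infty d\tau<\infty$, the solutions of the equation for $\Psi$ with $\Psi[-i]=e^{-\mu_0i}\psi_0$ lie between $ce^{\mu_0\tau}$ and $Ce^{\mu_0\tau}$ for $-i\le\tau\le0$. Pass to a limit as $i\to\infty$. For $\tau\ge0$ the potential decays exponentially. So $\Psi$ stays between positive constants and converges exponentially to a positive constant, which we normalize to $1$. Parabolic regularity gives the estimates for the derivatives. ◁

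**Proof of Theorem 3.6:** Let $\mathcal V(t)=V(\bar u[t])-c_N$. By Lemmas 3.2 and 3.3, $\dot{\mathcal V}=-d^2$ and $|\mathcal V|\le C(1+d)$. Thus $\dot{\mathcal V}\le-\mathcal V^2/(4C^2)$ whenever $|\mathcal V|\ge2C$. Integrating backward when $\mathcal V>0$ and forward when $\mathcal V<0$, we get

$$|\mathcal V(t)|\le2C+\frac{4C^2}{\min(t,T_1-t)}.$$

Hence $\int_{T_1/8}^{7T_1/8}d^2dt\le C$. Choose $t_1\in(T_1/8,T_1/4)$ and $t_2\in(3T_1/4,7T_1/8)$ at which $d\le C$. By (3.4), at these two times

$$cK^{p+1}\le E\le CK^{p+1}.\tag{4.8}$$

We show that (4.8) holds on all of $[t_1,t_2]$. For large $N$, at the times $t_1$ and $t_2$, the value of $|\bar u|$ at every critical point exceeds $M+1$ and the modulus of every real root of $f$. So both profiles have exactly $N$ nodal intervals, with the same signs. For each real root $c_*$, the function $\bar u-c_*$ therefore has the same number of zeros at $t_1$ and at $t_2$. By (Z) it has no multiple zero in between. Thus $(\bar u_x,f(\bar u))\ne(0,0)$ for $t_1<t<t_2$.

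By Lemma 3.1, the extrema of $E$ over $[t_1,t_2]\times[0,3]$ are attained at $t_1$ or $t_2$. This proves (4.8) on $[t_1,t_2]$, and hence (i).

It follows that $\mathcal D(t)=K^{-p-1}\|\bar u_t[t]\|_2^2$ has bounded integral over $(t_1,t_2)$. The Hardy–Littlewood maximal inequality gives $t_0\in(T_1/3,2T_1/3)$ with $\int_{t_0-\tau}^{t_0}\mathcal D\le C\tau$ for $0<\tau<t_0-t_1$. Since $\|\bar v_s\|_2^2=\mathcal D/N$, this is (iii).

Now let $N\to\infty$ and translate $\bar v$ by arbitrary points of $[-N^{3/2},0]\times[0,3N]$. A subsequence converges in $C^{1,2}_{loc}$ to a solution of (3.5) defined for all $s$, either on the line or on a half-line with a Dirichlet condition. In the second case we extend it by odd reflection. By Lemma 3.4 the limit is $kS(n\xi+\theta_0)$, with $k\geq k_0$. This proves (ii).

If (iv) failed along a sequence, we would normalize the eigenfunctions in $L^\infty$ and translate to their maximum points. The limit, reflected if necessary, would be a bounded nonzero solution of $\psi''+pn^2S^q(n\xi+\theta_0)\psi=\lambda\psi$ with $\gamma\le\lambda\le3\gamma<\mu n^2$. This contradicts Lemma 3.5. ◁

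**Proof of Lemma 3.7:** Let $\Pi(s)$ be the orthogonal projection onto the eigenfunctions of $L(s)$ with eigenvalue above $3\gamma$. It is a Riesz integral over a fixed contour, on which the resolvent is uniformly bounded from $L^2$ to $H^1$. Hence its rank is constant, and $\|\Pi'(s)\|=o(1)$ by (ii).

Fix $z\in[0,3N]$ and put $\rho=1/\cosh(\delta(\xi-z))$. The operator $\rho L\rho^{-1}-L$ has norm $O(\delta)$ from $H^1$ to $L^2$. The Riesz formula then gives

$$\|\rho\Pi\rho^{-1}-\Pi\|\le C\delta.\tag{4.9}$$

Consider the Dirichlet problem

$$h_s=L(s)h+bh-r,\qquad(I-\Pi(-s_*))h[-s_*]=0,\qquad\Pi(0)h[0]=0,\tag{4.10}$$

with $|b|\le\eta_0$. Put $\zeta=e^{-2\gamma s}\rho h$ and

$$\mathcal J=\|\Pi\zeta\|_2^2-\|\zeta-\Pi\zeta\|_2^2.$$

We have $(2\Pi-I)(L-2\gamma)=|L-2\gamma|$. This operator is bounded below both by $\gamma$ and by $-\partial_\xi^2-C$. Therefore

$$\tfrac12\mathcal J'\ge\big(c-C\delta-C\eta_0-o(1)\big)\|\zeta\|_{H^1}^2-e^{-2\gamma s}\|\rho r\|_2\|\zeta\|_2.$$

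For small $\delta$, (4.9) and the end conditions give $\mathcal J(0)\le0\le\mathcal J(-s_*)$. Fix $\delta$ and $\eta_0$ small. Integration yields

$$\int_{-s_*}^0e^{-4\gamma s}\|\rho h\|_2^2\,ds\le Cr^\sharp(z)^2.\tag{4.11}$$

In particular, (4.10) has at most one solution. It also has one, since the shooting map from the range of $\Pi(-s_*)$ to the range of $\Pi(0)$ is an injective linear map between spaces of equal finite dimension.

Let $Q(w)=f_N(\bar v+w)-f_N(\bar v)-f_N'(\bar v)w$. Let $\tilde Q$ be obtained by truncating the argument of $Q$ to $[-3\eta,3\eta]$. Its Lipschitz constant is $O(\eta)$. For small $\eta$, estimate (4.11) with $b=0$ and the contraction principle give a solution of

$$h_s=Lh+\tilde Q(w+h)-\tilde Q(w)-r$$

with the end conditions in (4.10). This $h$ solves (4.10) for some $|b|\le\eta_0$, so (4.11) holds for every $z$.

In one space dimension, the local parabolic estimate bounds $|h(s,z)|$ by the $L^2$ norms of $h$ and $r$ on a backward unit cylinder. Hence $|h(s,z)|\le Ce^{2\gamma s}r^\sharp(z)\le\eta$ for $s\ge1-s_*$. The truncation is inactive there, and $v=\bar v+w+h$ is the required solution. ◁

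The last auxiliary result controls the solution during and after the collapse.

**Lemma 4.1:** *Let $A,\lambda>0$. Let $u_a$ be smooth on $[0,1]\times[0,3]$, vanish at $x=0,3$, and satisfy*

$$\|u_a[t]\|_\infty^q+\|r[t]\|_q\le A\lambda e^{-\lambda t},\qquad r=\partial_tu_a-\partial_x^2u_a-f(u_a).$$

*There are $T_A,C_A>0$, depending only on $A$ and $f$, with the following property. Every solution of (3.1) with continuous initial profile and $\|u[0]-u_a[0]\|_q\le A$ exists on $[0,T_A]$, and $H=u-u_a$ satisfies*

$$\|H[t]\|_q+t^{1/(2q)}\|H[t]\|_\infty\le C_A.\tag{4.12}$$

*If $u_a=0$, then also $\|u[t]-e^{t\Delta}u[0]\|_\infty\le C_At^{1/4}$.*

**Proof of Lemma 4.1:** We have $H_t=H_{xx}+bH-r$ with $|b|\le C(1+|u_a|^q+|H|^q)$. As long as $t\le1$ and $\int_0^t\|H\|_\infty^q\le1$, the integral of $\|b\|_\infty$ is bounded in terms of $A$. The maximum principle then gives

$$|H[t]|\le C_A\Big(e^{t\Delta}|H[0]|+\int_0^te^{(t-t')\Delta}|r[t']|\,dt'\Big).$$

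Use $\|e^{t\Delta}\|_{L^q\to L^\infty}\le Ct^{-1/(2q)}$ and split the integral at $t/2$. This gives (4.12), uniformly in $\lambda$. Then $\int_0^t\|H\|_\infty^q\le2C_A^qt^{1/2}$, which closes the argument for small $T_A$.

If $u_a=0$, then $\|f(u[t])\|_q\le C_At^{-1/2}$. The last assertion follows from Duhamel's formula, since $\frac12-\frac1{2q}\ge\frac14$. ◁

**Proof of Theorem 3.8:** Extend $u_0,u_1$ continuously to $[0,3]$ with value zero at $x=3$. Solve (3.1) from $u_0$ for a time less than $T/4$. By (Z), the resulting smooth profile is zero or has finitely many critical points. After a modification in $(1,3]$, it is a function $v_0$ as in (3.2). Restart the clock and apply Theorem 3.6 with $T_1\le T/4$.

*Step 1: An approximate collapse.* Let $k(\xi),n(\xi),\theta(\xi)$ be the coordinates (3.6) of $\bar v[0]$. Put

$$e(\xi)=K^{-1}+b(\xi),\qquad b=|\bar v_s[0]|+|\bar v_{s\xi}[0]|.$$

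The function $\bar v_s$ solves a linear Dirichlet problem with bounded potential. So (iii) and parabolic smoothing give $\|b\|_2+\|b\|_\infty\le CN^{-1/2}$. The function $R=\bar v_{\xi\xi}+\bar v^p$ at $s=0$ satisfies $|R|+|R_\xi|\le Ce$. By (4.6),

$$|k_\xi|+|k_{\xi\xi}|+|\theta_\xi-n|+|\theta_{\xi\xi}|\le Ce.$$

For a smooth function $Z(\tau,\theta)$ and $i\in\{0,1\}$, the chain rule therefore gives

$$\big|(\partial_s-\partial_\xi^2)\big[k^iZ(n^2s,\theta)\big]-k^in^2(Z_\tau-Z_{\theta\theta})\big|\le Ce(\xi)(1+s^2)\big(i|Z|+|\nabla Z|+|\nabla^2Z|\big),\tag{4.13}$$

where $Z$ and its derivatives are evaluated at $(n^2s,\theta)$.

Translate $W$ and $\Psi$ in $\tau$, independently of $N$, so that $k|W-S|\le\eta$ for $\tau\le0$. Define

$$v_a(s,\xi)=kW(n^2s,\theta).$$

This function vanishes at $\xi=0,3N$. We apply Lemma 3.7 with $s_*=N^{3/2}$ and $w=v_a-\bar v[0]=k(W-S)$. Since $kn^2=k^p$ and $\mu n^2\ge5\gamma$, (4.13) gives

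$$|r(s,\xi)|\le Ce^{4\gamma s}\big(e(\xi)+|\bar v(s,\xi)-\bar v(0,\xi)|\big).$$

By (iii), $\|\bar v[s]-\bar v[0]\|_2\le C|s|N^{-1/2}$. Hence

$$r^\sharp\le CK^{-1}+b_1,\qquad\|b_1\|_2+\|b_1\|_\infty\le CN^{-1/2}.$$

We obtain a solution $v^0$ of (3.7) on $[1-N^{3/2},0]$ that satisfies (3.8).

*Step 2: Insertion of a profile.* Fix $g\in C_c^\infty((0,3))$. Constants in statements that involve $g$ may depend on $g$. Put

$$\Phi(s,\xi)=g(\xi/N)\Psi(n^2s,\theta).$$

By (4.13) and Lemma 3.5,

$$|\Phi_s-\Phi_{\xi\xi}-pv_a^q\Phi|\le\begin{cases}o(1)e^{4\gamma s},&s\le0,\\ o(1)e^{-cs}+CN^{-2},&s\ge0.\end{cases}\tag{4.14}$$

For $s\le0$, (ii) and (3.8) give $|v^0-v_a|\le o(1)(1+|s|)$. Apply Lemma 3.7 with $s_*=N^{3/2}-1$ and $w=v^0-\bar v+K^{-1}\Phi$. Since $v^0$ is an exact solution, (4.14) gives $|r|\le o(K^{-1})(1+|s|)e^{4\gamma s}$. So $\|r^\sharp\|_\infty=o(K^{-1})$. We obtain a solution $v^g$ of (3.7) on $[2-N^{3/2},0]$ with

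$$\|K(v^g-v^0)[0]-\Phi[0]\|_\infty=o(1).\tag{4.15}$$

Denote by $u^0,u^g,u_a$ the functions $v^0,v^g,v_a$ in the original variables.

*Step 3: The state $u^g[t_0]$ is reachable.* By construction, $|v^g-\bar v|\le Ce^{2\gamma s}$. At the time corresponding to $s=2-N^{3/2}$ we thus have

$$\|u^g-\bar u\|_\infty\le CK\exp(-\gamma N^{3/2}).$$

Apply Lemma 2.3 at this time, with $\hat u=u^g|_{[0,1]}$, $\tau=1/N$ and $\Lambda\le CN^2$. The radius in (2.2) is at least $\exp(-CN^{4/3})$, so the lemma applies for large $N$. We follow $\bar u$, then the trajectory given by the lemma, and then $u^g$. This steers $v_0|_{[0,1]}$ to $u^g[t_0]|_{[0,1]}$ in time $t_0$. From then on, we continue $u^0$ and $u^g$ as solutions of (3.1).

*Step 4: What survives the collapse.* If $\|b\|_2+\|b\|_\infty\le CN^{-1/2}$ in the variable $\xi$, then the $L^q$ norm of $Kb$ in the variable $x$ is at most

$$CKN^{-1/q-1/2}=CN^{1/q-1/2}\le C.$$

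Therefore $\|(u^0-u_a)[t_0]\|_q\le C$. By (4.15), the same holds for $u^g$.

For $s\ge0$, (4.13) gives $|\partial_sv_a-\partial_\xi^2v_a-f_N(v_a)|\le Ce(\xi)e^{-cs}$. So $u_a$ satisfies the hypothesis of Lemma 4.1 from time $t_0$ on, with $\lambda=cN^2$ and $A$ independent of $N$. Put $t_N=t_0+1/N$. Since $u_a[t_N]\to0$ uniformly, (4.12) gives

$$\|u^0[t_N]\|_q\le C_2,\tag{4.16}$$

where $C_2$ is independent of $N$ and $g$. Moreover, $\mathcal Y=1+\|u^0-u_a\|_\infty+\|u^g-u_a\|_\infty$ satisfies $\int_{t_0}^{t_N}\mathcal Y^q\,dt=o(1)$.

Let $a=\int_0^1f'(u^0+\lambda(u^g-u^0))d\lambda$. Then

$$\|a-pu_a^q\|_\infty\le C\big(\|u_a\|_\infty^{q-1}\mathcal Y+\mathcal Y^q\big).$$

Since $\int_{t_0}^{t_N}\|u_a\|_\infty^q\,dt\le C$, Hölder's inequality gives

$$\int_{t_0}^{t_N}\|a-pu_a^q\|_\infty\,dt=o(1),\qquad\int_{t_0}^{t_N}\|a\|_\infty\,dt\le C.$$

The function $Z=u^g-u^0-\Phi$ solves $Z_t=Z_{xx}+aZ+\tilde r$ with Dirichlet conditions. By (4.14) and the last display, $\int_{t_0}^{t_N}\|\tilde r\|_\infty dt=o(1)$. By (4.15), $Z[t_0]\to0$ uniformly. The maximum principle gives $Z[t_N]\to0$ uniformly. As $\Psi\to1$, we conclude that

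$$\|u^g[t_N]-u^0[t_N]-g\|_\infty\to0.\tag{4.17}$$

*Step 5: Choice of $g$.* By (4.16), along a subsequence $u^0[t_N]$ converges weakly in $L^q$ to some $u_*$ with $\|u_*\|_q\le C_2$. This limit does not depend on $g$. Put $A=2C_2+\|u_1\|_q+2$, and choose $0<t_*\le\min(T_A,T/4)$ with

$$C_At_*^{1/4}+\|e^{t_*\Delta}u_1-u_1\|_\infty<\epsilon/2.$$

Next choose $g\in C_c^\infty((0,3))$ with

$$\|u_*+g-u_1\|_q\le1,\qquad\|e^{t_*\Delta}(u_*+g-u_1)\|_\infty<\epsilon/2.$$

By (4.17), $u^g[t_N]$ converges weakly to $u_*+g$, and its $L^q$ norm is at most $A$ for large $N$. The operator $e^{t_*\Delta}$ is compact from $L^q$ to $C^0$. The last assertion of Lemma 4.1 now gives $\|u^g[t_N+t_*]-u_1\|_\infty<\epsilon$ for large $N$ in the subsequence. The total time is less than $T$. ◁

**Proof of Theorem 2.1:** (d)⇒(c). If $f$ is linear, use the classical $L^2$ approximate controllability on $(0,2)$ with controls in $(1,2)$ (see [11]), followed by a short free evolution.

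Otherwise, Theorem 3.8 and Lemma 2.3 with $\hat u=0$ steer $u_0$ exactly to $0$ in a time at most $T/2$. Theorem 3.8 also steers $0$ to within $\epsilon$ of $u_1$ in a time at most $T/2$. Waiting at $0$ in between makes the total time equal to $T$.

(c)⇒(b). Let $\tau=\min(1,T/2)$. Approach $\hat u[T-\tau]$ at time $T-\tau$ and apply Lemma 2.3.

(b)⇒(a). A steady state is a trajectory.

(a)⇒(d). Suppose that (d) fails. After replacing $u$ by $-u$ if necessary, $f$ has degree at least $2$ and negative leading coefficient. Then $f(s)\le Cs-cs^2$ for $s\ge0$, and $6e^{Ct}/(c(1-x)^2)$ is a supersolution. It bounds from above every trajectory with $u[0]=0$.

On $[0,1]\times[0,\frac12]$ such a trajectory is thus bounded above by the solution of

$$z_t=z_{xx}+Cz,\qquad z[0]=0,\qquad z(t,0)=0,\qquad z(t,\tfrac12)=24e^C/c.$$

For each $x<\frac12$, $z(T,x)\to0$ as $T\to0$. On the other hand, every sufficiently small positive slope at $x=0$ gives a steady state on $[0,1]$, which is positive somewhere in $(0,\frac12)$. This state cannot be reached from $0$ when $T$ is small, so (a) fails. ◁

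## 5. Concluding Remarks

For polynomial reaction terms vanishing at zero, small-time controllability between steady states is decided by the leading term alone. When it holds, it extends to all initial states and all target trajectories. In the nonlinear case it is the destabilizing sign of the leading term that helps. This sign allows a large oscillation to carry the influence of the input across the domain, and it provides the unstable modes through which the target is inserted.

The result is qualitative and the inputs are open-loop. Estimates of their size and feedback realizations are natural next questions. The present proof does not cover general non-polynomial reaction terms. It also does not cover higher space dimensions, since it relies on the zero number and on the first integral $E$.
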